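\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\I}{\mathbb I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\mathsf r}
\newcommand{\nn}{\mathsf n}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ret}{Ret}
\DeclareMathOperator{\Var}{Var}
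\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Continuity of the Anderson Transition for\\ Random Quantum Walks on Nonamenable Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Random Quantum Walks with i.i.d.\ uniform phases, and the Anderson model with Cauchy potential, on Cayley graphs of nonamenable sofic groups. We prove that the Anderson transition is continuous. The escape probability, which is positive exactly in the absolutely continuous phase, is a continuous function of the parameters, whatever the strength of the disorder. Hence the delocalised phase is open and the order parameter vanishes at every critical point. For time reversal invariant walks and for the Anderson model this holds on every such group, and continuity extends to local limits of uniformly nonamenable graphs. For walks without time reversal symmetry it holds when the group is hyperbolic. The proof is a finite size criterion for delocalisation.
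\end{abstract}

\section{Introduction}

Random Quantum Walks (RQWs) are discrete time counterparts of the Anderson model. A particle with $2d$ internal states moves on a graph of degree $2d$, driven by a unitary coin $C$ and by frozen random phases. Localisation holds in dimension one \cite{JM} and, on other graphs, for coins close to suitable permutation matrices \cite{J,JSW}. On trees, Hamza and Joye found both localised and absolutely continuous regimes \cite{HJ}, so that a transition must occur as the coin varies. Asch and Joye then turned to coins far from all permutation matrices, and bounded the localisation length of balanced walks from below \cite{AJ}. For the Anderson model, extended states are known on trees \cite{Kl,ASW,AW} and on hyperbolic lattices \cite{BO}, and the preprint \cite{OA1} obtains them on $\Z^d$, $d\geq3$, at weak disorder. On trees of large degree, where an exact recursion is available, the mobility edge has been located \cite{AL}.

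These results leave open how one phase turns into the other. Mott proposed that the metal disappears with a jump \cite{Mo}, whereas scaling theory predicts a continuous transition \cite{AALR}. On trees, supersymmetric computations predict that the order parameter vanishes continuously, although other quantities jump \cite{Z,MF}. Localisation is an open condition, because it can be certified in a finite volume \cite{ASFH}. To exclude a jump one needs a similar certificate for delocalisation, valid in the \emph{whole} delocalised phase and not only at weak disorder. The analogous problem for percolation is the absence of infinite clusters at criticality, which Benjamini, Lyons, Peres and Schramm solved on nonamenable groups \cite{BLPS}. We know of no such result for the Anderson transition on a graph with cycles.

The present paper provides one. Our order parameter $\theta$ is the probability that the walker, monitored at its initial state as in \cite{GVWW}, never comes back. It is positive exactly when the spectrum is absolutely continuous. Theorem \ref{thm:walks} states that $\theta$ is continuous on the set of coins without zero entries, which contains all balanced coins. This is proved for time reversal invariant walks on all nonamenable sofic groups, and for the walks of \cite{HJ,AJ} on those which are hyperbolic. Theorem \ref{thm:anderson} is the same statement for the Anderson model with Cauchy potential, jointly in energy and disorder. For the two time reversal invariant models, $\theta$ is also continuous in the graph, a counterpart of the locality theorems for percolation \cite{BNP,Hu}. Nonamenability is essential to our argument, and the question remains open on $\Z^d$.

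We open a random set of sites to the outside, and close them one at a time. On average, a closing acts on the transmission probabilities as the elimination of a state from a Markov chain, see Section \ref{sec:ports}. Such ports go back to B\"uttiker \cite{Bu}. Closing them and comparing with a classical network is also the mechanism of \cite{OA1,OA2}, and a related comparison appears in \cite{Sa}. Two new estimates carry the proof. Section \ref{sec:criterion} shows that if at one stage finite cells retain little of the transition probability, then all later closings barely lower the escape probability. Sections \ref{sec:flat} and \ref{sec:retention} show that such a stage is always reached, after a time which is locally uniform in the parameters. They borrow the trifurcation count of \cite{BK} and the idea of estimating a cut norm by sampling \cite{AVKK}. Section \ref{sec:end} concludes, and the Appendix derives the spectral statements.

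\section{Random Quantum Walks on Cayley Graphs}

\subsection{The models}

Let $F_d$ be the free group with alphabet $A_{2d}=\{a_1^{\pm1},\dots,a_d^{\pm1}\}$. By a group we mean a quotient $\Gamma$ of $F_d$ in which the $2d$ letters remain distinct. We identify it with its Cayley graph, with root $e$, edges $(g,g\sigma)$ and balls $B_R$ centred at $e$. It is \emph{nonamenable} if the spectral radius $\rho(\Gamma)$ of simple random walk is less than one. It is \emph{sofic} if there are finite sets $X_n$ with a right action of $F_d$ such that, for every $R$, the proportion of vertices whose labelled $R$-ball is isomorphic to $B_R$ tends to one. All residually finite groups are sofic, in particular all finitely generated linear groups.

For $\rho<1$, let $\cG_\rho$ be the set of sofic groups with $\rho(\Gamma)\leq\rho$. We write $\Gamma_k\to\Gamma$ if, for every $R$, the labelled $R$-balls agree for large $k$.

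On $l^2(\Gamma)\otimes\C^{2d}$, let $\D_\omega$ be the diagonal operator whose entries $z_{g\otimes\tau}$ are i.i.d.\ and uniform on the unit circle. For $C\in U(2d)$ put
\[
U(C)\,g\otimes\tau=\sum_{\sigma}C_{\sigma\tau}\,g\sigma\otimes\sigma,\qquad
W(C)=(\I\otimes C^T)\,\mathbb F\,(\I\otimes C),
\]
where $\mathbb F\,g\otimes\sigma=g\sigma\otimes\sigma^{-1}$. The two walks are
\[
U_\omega(C)=\D_\omega U(C),\qquad W_\omega(C)=\D_\omega W(C).
\]
The first is the walk of \cite{HJ,AJ}. The second is its time reversal invariant version: $W(C)$ is a symmetric matrix, and $W_\omega(C)$ is equivalent to the walk with shift $\mathbb F$ and symmetric random coins $C\D_\omega(g)C^T$. We denote by $\cU$ the set of coins without zero entries.

The third model is the Anderson Hamiltonian $H_\gamma=\Delta+V$ on $l^2(\Gamma)$. Here $\Delta$ is the adjacency matrix, and the $V_g$ are i.i.d.\ with density $\gamma/(\pi(v^2+\gamma^2))$, $\gamma>0$.

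\subsection{Escape probability}

Let $\mathsf U$ be one of the walks, $x=e\otimes\tau$, and $\Pi$ the projection on $x^\perp$. The amplitude of first return at time $k$ is $b_k(x)=\langle x,\mathsf U(\Pi\mathsf U)^{k-1}x\rangle$, see \cite{GVWW}.

\begin{definition}
The escape probability of the walk is
\[
\theta(\Gamma,C)=1-\frac1{2d}\sum_{\tau\in A_{2d}}\sum_{k\geq1}\E|b_k(e\otimes\tau)|^2 .
\]
\end{definition}

\begin{thm}\label{thm:walks}
Let $\rho<1$.
\begin{itemize}
\item[i)] For $W_\omega$, the function $\theta$ is continuous on $\cG_\rho\times\cU$.
\item[ii)] For $U_\omega$ and $\Gamma\in\cG_\rho$ hyperbolic, $\theta(\Gamma,\cdot)$ is continuous on $\cU$.
\end{itemize}
In both cases, the spectrum is almost surely purely absolutely continuous if $\theta>0$, and purely singular if $\theta=0$. Thus the delocalised coins form an open subset of $\cU$, and at every coin of its boundary in $\cU$ the walk is recurrent and has no absolutely continuous spectrum.
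\end{thm}

For $H_\gamma$, define the self-energy by $\langle e,(H_\gamma-\zeta)^{-1}e\rangle=(V_e-\zeta-\Sigma(\zeta))^{-1}$.

\begin{thm}\label{thm:anderson}
Let $\rho<1$. For every $(\Gamma,E,\gamma)\in\cG_\rho\times\R\times(0,\infty)$ the limit
\begin{equation}\label{thetaH}
\theta(\Gamma,E,\gamma)=\lim_{\eps\downarrow0}\ \E\,\frac{4\gamma\,\Im\Sigma(E+i\eps)}{|E+\Sigma(E+i\eps)+i\gamma|^2}
\end{equation}
exists, and it is jointly continuous. Almost surely, the open set $\{E:\theta>0\}$ lies in the spectrum of $H_\gamma$, the spectrum is purely absolutely continuous on it, and purely singular on its complement.
\end{thm}

\begin{rems}
i) If $\theta>0$ the walker leaves every finite set, so that the localisation length of \cite{AJ} is infinite.

ii) Both phases occur. See \cite{HJ} for $U_\omega$ on trees, and \cite{AM,Kl} for $H_\gamma$. For $W_\omega$, Remark \ref{rem:balanced} shows that all balanced coins are delocalised when $\rho(\Gamma)$ is small.

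iii) Let $\Gamma_k\in\cG_\rho$ have girth tending to infinity. For $W_\omega$ and $H_\gamma$, every compact subset of the delocalised phase of the tree lies in the delocalised phase of $\Gamma_k$ for large $k$.

iv) Some restriction on the coin is needed. For $U_\omega$ on the tree, $C=\I$ has $\theta=1$. It is a limit of coins which only couple $a_j$ with $a_j^{-1}$, and these have $\theta=0$ by \cite{JM}.
\end{rems}

\section{From Quantum Walks to Markov Chains}\label{sec:ports}

\subsection{Opening and closing ports}

Let $S$ be unitary on $l^2(\cX)$, where $\cX$ is a countable set of \emph{sites}, and let $(z_x)_{x\in\cX}$ be i.i.d.\ uniform phases. Let $\Lambda\subset\cX$ have finite complement $B$, and put $Z=\mathrm{diag}(z_x)_{x\in B}$. The sites of $\Lambda$ are \emph{open ports}, those of $B$ are \emph{closed}. Solving $\beta=S\alpha$ with the feedback $\alpha_B=Z\beta_B$ gives $\beta_\Lambda=S^\Lambda\alpha_\Lambda$, where
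\begin{equation}\label{SL}
S^\Lambda=S_{\Lambda\Lambda}+S_{\Lambda B}Z(1-S_{BB}Z)^{-1}S_{B\Lambda}.
\end{equation}
This is a holomorphic contraction on the polydisc, and it is unitary almost everywhere on the torus. It is symmetric if $S$ is. Ports may be closed in any order, and the mean value property gives
\begin{equation}\label{mean}
\E\big(S^{\Lambda'}_{ij}\,\big|\,(z_x)_{x\notin\Lambda}\big)=S^\Lambda_{ij},\qquad i,j\in\Lambda'\subset\Lambda .
\end{equation}

The matrix $P_{ij}=|S^\Lambda_{ij}|^2$ is doubly stochastic. For an open port $p$ and $i,j\neq p$, put
\[
w_p=1-P_{pp},\quad u_i=S^\Lambda_{ip}/\sqrt{w_p},\quad v_j=S^\Lambda_{pj}/\sqrt{w_p},\quad \nu_p(i)=|u_i|^2,\quad \nu^*_p(j)=|v_j|^2 .
\]
Thus $\nu_p$ and $\nu_p^*$ are probability measures. If $w_p=0$, we set all these quantities, and all quotients by $w_p$, equal to zero. Closing $p$ produces
\begin{equation}\label{close}
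S'_{ij}=S^\Lambda_{ij}+\zeta_pS^\Lambda_{ip}S^\Lambda_{pj}=S^\Lambda_{ij}+\xi_pu_iv_j,\qquad
\zeta_p=\frac{z_p}{1-z_pS^\Lambda_{pp}},\quad\xi_p=w_p\zeta_p .
\end{equation}
One has $|\xi_p|\leq2$. Averaging over $z_p$ gives $\E\xi_p=\E\xi_p^2=0$ and $\E|\xi_p|^2=w_p$, so that
\begin{equation}\label{trace}
\E P'_{ij}=P_{ij}+P_{ip}P_{pj}/w_p .
\end{equation}
The right hand side is the Markov chain $P$ observed outside $p$.

For a closed site $x$ and $j\in\Lambda$, let $\psi_x(j)=S^{\Lambda\cup\{x\}}_{jx}$ and $\psi^*_x(j)=S^{\Lambda\cup\{x\}}_{xj}$. These are the waves emitted and received at $x$. The next lemma compares the waves of neighbouring sites.

\begin{lem}\label{lem:nb}
Let $0<\eps<1$ and $c_\eps=\eps^2e^{-1/\eps}/8$.
\begin{itemize}
\item[i)] If $a,b\in\C$, $|r|<1$ and $\zeta=z/(1-zr)$ with $z$ uniform, then $|a+\zeta b|\geq\frac\eps4\max(|a|,|b|)$ with probability at least $1-\eps$.
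\item[ii)] Let $x\neq y$ be closed, $S_{yx}\neq0$, and $\eps'=\eps(2+\ln(1/|S_{yx}|))$. If $j\in\Lambda$ is a random port chosen independently of $z_y$, then $\P(|\psi_x(j)|<c_\eps|\psi_y(j)|)\leq\eps'$.
\item[iii)] With probability at least $1-2\eps'$,
\[
\sum_j\min(|\psi_x(j)|^2,|\psi_y(j)|^2)\geq\tfrac12c_\eps^2\|\psi_y\|^2 .
\]
\end{itemize}
\end{lem}

\begin{proof}
i) We have $|a+\zeta b|\geq\frac12|a+z(b-ra)|$ and $\max(|a|,|b-ra|)\geq\frac12\max(|a|,|b|)$. For any $a',b'$, the event $|a'+zb'|<\eps\max(|a'|,|b'|)$ has probability at most $\arcsin(\eps)/\pi$.

ii) Let $\tilde S=S^{\Lambda\cup\{x,y\}}$, $s=\tilde S_{yx}$ and $\mu=\max(|\tilde S_{jx}|,|\tilde S_{jy}|)$. By (\ref{close}),
\[
\psi_x(j)=\tilde S_{jx}+\zeta_y\tilde S_{jy}s,\qquad\psi_y(j)=\tilde S_{jy}+\zeta_x\tilde S_{jx}\tilde S_{xy}.
\]
By i), $|\psi_x(j)|\geq\eps|s|\mu/4$ except with probability $\eps$. Since $\E|\zeta_x\tilde S_{xy}|^2\leq1$, we have $|\psi_y(j)|\leq2\mu/\eps$ except with probability $\eps$. Finally $|s|\leq1$, and $\E\ln|s|\geq\ln|S_{yx}|$ by subharmonicity. So $|s|\geq e^{-1/\eps}$ except with probability $\eps\ln(1/|S_{yx}|)$.

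iii) The vector $\psi_y$ does not depend on $z_y$. Apply ii) with $j$ drawn from $|\psi_y|^2/\|\psi_y\|^2$, and use Markov's inequality.
\end{proof}

\subsection{Scattering matrices of the three models}

For the walks, let $S=U(C)$ or $W(C)$, with $m=2d$ sites above each vertex. For the Anderson model, let $m=1$ and
\[
S=\frac{\Delta-E+i\gamma}{\Delta-E-i\gamma},\qquad z_x=\frac{V_x+i\gamma}{V_x-i\gamma}.
\]
The $z_x$ are then uniform. Writing $\alpha=(\Delta-E-i\gamma)\psi$ and $\beta=(\Delta-E+i\gamma)\psi$, one finds
\begin{equation}\label{SH}
S^\Lambda=1+2i\gamma\big[(\Delta+V^\Lambda-E)^{-1}\big]_{\Lambda\Lambda},
\end{equation}
where $V^\Lambda$ equals $-i\gamma$ on $\Lambda$ and $V$ elsewhere. In all three cases the directed graph of nonzero entries of $S$ is strongly connected. For the walks this follows from $C\in\cU$. For the Anderson model, $S$ is symmetric and a projection commuting with $S$ commutes with $\Delta$.

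For finite $B\ni x$ let $\rr^B_x=S^{B^c\cup\{x\}}_{xx}$. By (\ref{mean}) this is a bounded martingale in $B$, and we call its limit $\rr_x$. From now on we use the definition
\begin{equation}\label{theta}
\theta=1-\frac1m\sum_{x\text{ above }e}\E|\rr_x|^2 .
\end{equation}
The Appendix shows that it agrees with the previous ones. Let $\theta_R$ be the same expression with $\rr_x^B$ in place of $\rr_x$, where $B$ is the set of sites above $B_R$. Then $\theta_R\downarrow\theta$. By (\ref{SL}) and dominated convergence, $\theta_R$ is continuous in the block $S_{BB}$, and hence in the group and the parameters. The continuity statements therefore follow from the next result.

\begin{thm}\label{thm:uniform}
In each of the settings of Theorems \ref{thm:walks} and \ref{thm:anderson}, every point of the parameter space has a neighbourhood on which $\theta_R\to\theta$ uniformly.
\end{thm}

\subsection{Finite graphs}

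The formulas defining $S$ make sense on the finite graphs $X_n$, where they give unitary matrices on $N=m|X_n|$ sites. The distance between two sites is that between their vertices. There are constants $M,\kappa>0$, uniform on a neighbourhood of a given point of the parameter space, with the following properties. We fix this neighbourhood.

\smallskip
(a) \emph{For every $x$, $\sum_y|S_{yx}|^2\dist(x,y)\leq M$.} This is clear for the walks. For the Anderson model it follows from $\|[\dist(x,\cdot),S]\|\leq4d/\gamma$. Comparing $|S_{yx}|^2$ with $(4d)^{-\dist(x,y)}/(2m)$, we deduce
\begin{equation}\label{entropy}
\sum_y|S_{yx}|^2\ln(1/|S_{yx}|^2)\leq\ln(2m)+M\ln(4d).
\end{equation}

(b) \emph{For every $R$, all but $o(|X_n|)$ of the $R$-balls are isomorphic to $B_R$ and carry a block of $S$ within $o(1)$ of the block on $\Gamma$.} We call these balls \emph{good}. For the Anderson model, approximate $S$ by polynomials in $\Delta$.

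\smallskip
(c) \emph{For $n$ large, real functions $\phi$ supported in a good $R$-ball satisfy}
\begin{equation}\label{gap}
\sum_{x,y}|S_{yx}|^2(\phi(x)-\phi(y))^2\geq\kappa\|\phi\|^2 .
\end{equation}
The left hand side equals $2\|\phi\|^2-2\sum|S_{yx}|^2\phi(x)\phi(y)$, so by (b) it suffices to check this on $\Gamma$. Join $e\otimes\tau$ to $\sigma\otimes\tau$, for all $\sigma,\tau$, by a path of nonzero entries of $S$. These finitely many paths persist for nearby groups and parameters, and their translates use each edge a bounded number of times. So the left hand side dominates a multiple of the Dirichlet form of simple random walk, which is at least $(1-\rho)\|\phi\|^2$.

\smallskip
On $X_n$, let $(t_x)$ be independent exponential times of mean one, and $\Lambda_t=\{x:t_x>t\}$. Each open port thus closes at rate one. The quantities $P,w,\nu,\nu^*$ at time $t$ are those of $S^{\Lambda_t}$. Put
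\[
\Theta_n(t)=\frac{e^t}N\,\E\sum_{i\in\Lambda_t}w_i .
\]

\begin{lem}\label{lem:local}
For all $t$ and $R$,
\begin{equation}\label{tight}
\E\sum_{i,j\in\Lambda_t}P_{ij}\dist(i,j)\leq MN,
\end{equation}
\begin{equation}\label{compare}
\theta_R-\frac{Me^{2t}}R\leq\liminf_n\Theta_n(t)\leq\limsup_n\Theta_n(t)\leq\theta_R+m|B_R|e^{-t}.
\end{equation}
\end{lem}

\begin{proof}
By (\ref{trace}) and the triangle inequality, a closing does not increase the mean of $\sum P_{ij}\dist(i,j)$. This gives (\ref{tight}).

Next, $\Theta_n(t)$ is the average over $x$ of $1-\E|S_{xx}^{\Lambda_t\cup\{x\}}|^2$. By (\ref{mean}), this increases when more ports are opened. Let $\Theta'$ be its value when all sites at distance more than $R$ from $x$ are opened as well. By (b),
\[
\theta_R-o(1)\leq\Theta'\leq\theta_R+m|B_R|e^{-t}+o(1).
\]
The difference $\Theta'-\Theta_n(t)$ is an averaged conditional variance of $S_{xx}^{\Lambda_t\cup\{x\}}$ with respect to the distant phases. By (\ref{close}), the variance in a single $z_y$ is at most $|S_{yx}^{\Lambda_t\cup\{x,y\}}|^2$. The Efron--Stein inequality and (\ref{tight}) give
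\[
\Theta'-\Theta_n(t)\leq\frac{e^{2t}}N\,\E\sum_{\dist(i,j)>R}P_{ij}\leq\frac{Me^{2t}}R.\qedhere
\]
\end{proof}

\section{Lower Bound on the Escape Probability}\label{sec:criterion}

\begin{definition}
The \emph{retention} at time $t$ is
\[
\Ret(t)=\sup_r\limsup_n\frac{e^t}N\,\E\max\sum_a\ \sum_{i,j\in A_a,\ i\neq j}P_{ij}.
\]
The maximum is over all families of disjoint \emph{cells} $A_a\subset\Lambda_t$, each contained in a ball of radius $r$.
\end{definition}

In this section $K$ denotes absolute constants.

\begin{prop}\label{prop:criterion}
If $\Ret(t)\leq\eps<1$, then
\[
\theta\geq\liminf_n\Theta_n(t)-K(\ln(1/\eps))^{-1/5}.
\]
\end{prop}

The idea is to give each transition a credit $\ln(1+Q_{ij}/P_{ij})$, where $Q$ is a kernel of norm at most one. Credits add when two transitions are joined, while interference costs only a bounded amount. A transition which returns to its starting point has little credit.

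For a nonnegative kernel $Q$, let $\|Q\|_r$ be the largest $l^2$ operator norm of its restriction to a ball of radius $r$. Put $\varphi(y)=1/(1+y)$ and, for $g>0$,
\[
J_g(p,q)=p\,\varphi\big(g^{-1}\ln(1+q/p)\big),\qquad J_g(0,q)=0 .
\]
The function $q\mapsto J_g(1,q)$ is convex and decreasing. Hence $J_g$ is convex and homogeneous, and therefore subadditive. Our potential is
\[
\Phi_{g,r}(S^\Lambda)=\sum_iP_{ii}+\inf_{\|Q\|_r\leq1}\ \sum_{i\neq j}J_g(P_{ij},Q_{ij}).
\]

\begin{lem}\label{lem:step}
Let $g\geq16$, $\alpha=g^{-1/4}$ and $g'=g(1+\alpha/2)$. Given $S^\Lambda$, close each port independently with probability $\alpha$, and call the result $S'$. Then for all $r,R$,
\[
\frac{\E\,\Phi_{g',r}(S')}{1-\alpha}\leq\Phi_{g,r+R}(S^\Lambda)+K\alpha^2|\Lambda|+K\!\!\sum_{\dist(i,j)>R}\!\!P_{ij}.
\]
\end{lem}

\begin{proof}
Call a pair \emph{long} if its distance exceeds $R$, and let $L$ be the last sum. Take $Q$ with $\|Q\|_{r+R}\leq1$, and set it to zero on the diagonal and on long pairs. This costs at most $L$, and now all entries of $Q$ are at most one. Put $y_{ij}=g'^{-1}\ln(1+Q_{ij}/P_{ij})$, with $y_{ij}=0$ if $P_{ij}=0$.

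Let $\hat P$ be $P$ with the diagonal and the long pairs removed. On the surviving ports, define
\[
\tilde Q=Q+\alpha^{-1}(Q+\hat P)^2,\qquad Q'=\alpha\tilde Q/5,
\]
where the square is taken on $\Lambda$. Since $\|Q+\hat P\|_{r+R}\leq2$, we have $\|Q'\|_r\leq1$.

\emph{Interference.} Let $B$ be the set of ports being closed, and $B_0=\{p\in B:w_p\geq\alpha\}$. Write $\E_z$ for the average over their phases. For surviving $i,j$,
\[
S'_{ij}=Y_{ij}+Y'_{ij},\qquad Y_{ij}=S^\Lambda_{ij}+\sum_{p\in B_0}\zeta_pS^\Lambda_{ip}S^\Lambda_{pj}.
\]
By (\ref{mean}) and (\ref{close}), the remainder $Y'_{ij}$ is orthogonal to $Y_{ij}$. We have
\[
\bar P_{ij}:=\E_z|Y_{ij}|^2=P_{ij}+\sum_{p\in B_0}P_{ip}P_{pj}/w_p .
\]
Independence and $\E|\xi_p|^4\leq4w_p$ give $\E_z|Y_{ij}|^4\leq K\bar P_{ij}^2/\alpha$. Since $S'$ is unitary,
\[
\sum_{i,j\notin B}\E_z|Y'_{ij}|^2\leq\sum_{p\in B\setminus B_0}w_p+\sum_{p\in B}\ \sum_{i\in B\setminus\{p\}}P_{ip}.
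\]
The mean of the right hand side over $B$ is at most $2\alpha^2|\Lambda|$.

Fix $i\neq j$ and drop the indices. We have
\[
\ln(1+Q'/P')\geq\ln(1+\tilde Q/\bar P)-5P'/(\alpha\bar P).
\]
The function $\varphi$ is $1$-Lipschitz with values in $[0,1]$. Hence
\[
J_{g'}(P',Q')\leq\frac{P'}{\bar P}J_{g'}(\bar P,\tilde Q)+P'\min\Big(1,\frac{5P'}{g\alpha\bar P}\Big).
\]
Using $P'\leq4\max(|Y|^2,|Y'|^2)$ and $g=\alpha^{-4}$, we obtain
\[
\E_zJ_{g'}(P',Q')\leq J_{g'}(\bar P,\tilde Q)+5\,\E_z|Y'|^2+K\alpha^2\bar P .
\]
This also holds if $\bar P=0$. The last two terms contribute $K\alpha^2|\Lambda|$ in total.

\emph{Addition of credits.} For $p\in B_0$ with neither $(i,p)$ nor $(p,j)$ long, pair the term $P_{ip}P_{pj}/w_p$ of $\bar P_{ij}$ with the portion
\[
\big[(P_{ip}+Q_{ip})(P_{pj}+Q_{pj})-P_{ip}P_{pj}\big]/w_p
\]
of $\tilde Q_{ij}$. Subadditivity gives
\[
J_{g'}(\bar P_{ij},\tilde Q_{ij})\leq P_{ij}\varphi(y_{ij})+\sum_{p\in B}\frac{P_{ip}P_{pj}}{w_p}\varphi(y_{ip}+y_{pj}),
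\]
up to terms involving a long pair, whose sum over $i,j$ is at most $2L$.

On the diagonal, $\E_zP'_{ii}=\bar P_{ii}+\E_z|Y'_{ii}|^2$. There we use $1\leq\varphi(y_{ip}+y_{pi})+y_{ip}+y_{pi}$. Since $P_{ip}y_{ip}\leq Q_{ip}/g'\leq1/g$, the extra terms sum to at most $2/g$ for each $p$.

Now average over $B$ and divide by $1-\alpha$. Up to the errors already listed, the result is at most
\[
\sum_iP_{ii}+(1-\alpha)\sum_{i\neq j}P_{ij}\varphi(y_{ij})+\alpha\sum_p\sum_{i,j\neq p}\frac{P_{ip}P_{pj}}{w_p}\varphi(y_{ip}+y_{pj}).
\]
By convexity, $\varphi(y+y')\leq\frac12\varphi(2y)+\frac12\varphi(2y')$. So the triple sum is at most $\sum_{i\neq j}P_{ij}\varphi(2y_{ij})$. Finally, clearing denominators shows that
\[
(1-\alpha)\varphi(y)+\alpha\varphi(2y)\leq\varphi((1+\alpha/2)y),\qquad y\geq0,
\]
and $P_{ij}\varphi((1+\alpha/2)y_{ij})=J_g(P_{ij},Q_{ij})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
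We may assume that $\eps$ is small. Let $g_0=g\geq16$ and $s_0=t$, and define
\[
\alpha_k=g_k^{-1/4},\qquad g_{k+1}=g_k(1+\alpha_k/2),\qquad s_{k+1}=s_k-\ln(1-\alpha_k).
\]
Then $s_k\to\infty$. Also $\alpha_k^2\leq K(\alpha_k-\alpha_{k+1})$, so that $\sum\alpha_k^2\leq Kg^{-1/4}$. Apply Lemma \ref{lem:step} $k$ times, and use $\Phi\geq\sum P_{ii}$ and (\ref{tight}). This gives
\[
1-\Theta_n(s_k)\leq\frac{e^t}N\E\,\Phi_{g,kR}(S^{\Lambda_t})+Kg^{-1/4}+\frac{KkMe^{s_k}}R .
\]
Let $n$, $R$ and $k$ tend to infinity, in this order. By (\ref{compare}),
\begin{equation}\label{iter}
1-\theta\leq\sup_r\limsup_n\frac{e^t}N\E\,\Phi_{g,r}(S^{\Lambda_t})+Kg^{-1/4}.
\end{equation}

It remains to choose $Q$ at time $t$. Let $P^0$ be the off-diagonal part of $P$, and $\beta=\sqrt\eps$. As long as possible, remove from $\Lambda_t$ a set $A$ which lies in a ball of radius $r$ and satisfies $\sum_{i,j\in A}P^0_{ij}>\beta|A|$. The removed sets form a family of cells. So the expected number of removed ports is at most $(\beta+o(1))e^{-t}N$.

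Let $\phi\geq0$ be supported on the remaining ports of a ball of radius $r$. Integrating over the level sets of $\phi^2$ gives $\sum P^0_{ij}\min(\phi_i,\phi_j)^2\leq\beta\|\phi\|^2$. Also $\sum P^0_{ij}\max(\phi_i,\phi_j)^2\leq2\|\phi\|^2$. By Cauchy--Schwarz, $\langle\phi,P^0\phi\rangle\leq\sqrt{2\beta}\|\phi\|^2$. As $P^0$ has nonnegative entries, it follows that $Q=P^0/\sqrt{8\beta}$, restricted to the remaining ports, has $\|Q\|_r\leq1$. Hence
\[
\frac{e^t}N\E\,\Phi_{g,r}(S^{\Lambda_t})\leq1-\Theta_n(t)+2\sqrt\eps+\frac{Kg}{\ln(1/\eps)}+o(1).
\]
Insert this in (\ref{iter}) with $g=(\ln(1/\eps))^{4/5}$.
\end{proof}

\begin{rem}\label{rem:balanced}
If $C$ is balanced, that is $|C_{\sigma\tau}|^2=1/(2d)$, the entries of $W(C)$ between neighbouring vertices have modulus $1/(2d)$. Then $\Ret(0)\leq\rho(\Gamma)$, and $\theta\geq1-K(\ln(1/\rho(\Gamma)))^{-1/5}$. So all time reversal invariant balanced walks are delocalised as soon as $\rho(\Gamma)$ is below an absolute constant.
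\end{rem}

\section{Flatness of the Transition Probabilities}\label{sec:flat}

To bound the retention, we first need a stretch of time during which no single transition is likely. Put
\[
I_n(t)=\frac{e^t}N\,\E\sum_{i,j\in\Lambda_t,\ i\neq j}P_{ij}^2\leq1 .
\]

\begin{prop}\label{prop:flat}
For all $T,\delta>0$ there is $t_*$, uniform on our neighbourhood, with the following property. For some $t\in[1/\delta,t_*]$, the bound $\int_t^{t+T}I_n(s)\,ds\leq\delta$ holds along a subsequence of $n$.
\end{prop}

\subsection{Time reversal invariant models}

Here $S$ is symmetric. By (\ref{trace}),
\[
-\Theta_n'(t)=\frac{e^t}N\,\E\sum_{i\neq p}\frac{P_{ip}P_{pi}}{w_p}\geq I_n(t).
\]
Hence $\int_0^\infty I_n\leq1$. Among $\lceil1/\delta\rceil$ consecutive intervals of length $T$ starting at $1/\delta$, one therefore works for infinitely many $n$. This is the only place where the symmetry is used. \qed

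\subsection{The walk $U_\omega$ on a hyperbolic group}

Expanding $|S'_{ij}|^4$ with (\ref{close}), we get
\[
\E P_{ij}'^2\leq P_{ij}^2+Kw_p\big(P_{ij}\nu_p(i)\nu_p^*(j)+\nu_p(i)^2\nu_p^*(j)^2\big).
\]
The sum of the bracket over $i,j$ is at most $2\min(\|\nu_p\|_\infty,\|\nu_p^*\|_\infty)$. Therefore $I_n'\leq-I_n+K\tilde I_n$, where
\[
\tilde I_n(t)=\frac1N\sum_x\E\big(\min(\|\psi_x\|_\infty^2,\|\psi_x^*\|_\infty^2)\,\big|\,x\notin\Lambda_t\big)\leq1 .
\]
By Gronwall's and Fatou's lemmas, it suffices to show that $\limsup_n\tilde I_n(t)\to0$ as $t\to\infty$, uniformly over coins whose entries are bounded below in modulus.

We use three standard facts on a nonamenable hyperbolic group \cite{GH}. First, $\bar\Gamma=\Gamma\cup\partial\Gamma$ is a compact metric space on which $\Gamma$ acts by homeomorphisms, and points of $\Gamma$ at a distance bounded below in this metric have bounded Gromov product at $e$. Second, $\partial\Gamma$ carries no invariant probability measure. Third, call $g$ an \emph{$L$-centre} of three points if their pairwise Gromov products at $g$ are at most $L$. Then the number of $L$-centres of a triple is bounded in terms of $L$ and $\Gamma$.

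Suppose that the claim fails. There are then $c>0$, times $t_k\to\infty$, coins $C_k$, and arbitrarily large $n_k$ with $\tilde I_{n_k}(t_k)\geq c$. Let $R_k=e^{2t_k}$, and choose $n_k$ so that all but $o(|X_{n_k}|)$ balls of radius $10R_k$ are good. Pick a uniform root, and identify its ball of radius $10R_k$ with the corresponding ball of $\Gamma$.

For a closed site $x$ and $l\geq1$, let $Z_{x,l}\subset\bar\Gamma$ be the set of vertices of the ports $j$ with $|\psi_x(j)|\geq1/l$ and $\dist(x,j)\leq R_k$. Define $Z^*_{x,l}$ from $\psi^*_x$ in the same way. These sets have at most $l^2$ points. By (\ref{tight}), the restriction on the distance is void with probability tending to one. A given site is closed with probability tending to one.

Take a subsequential limit in law of all these sets, in the Hausdorff topology. The limit is $\Gamma$-invariant, and its sets lie in $\partial\Gamma$. For some $x$ above $e$ and some $l$, both $Z_{x,l}$ and $Z_{x,l}^*$ are nonempty with positive probability.

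If $S_{yx}\neq0$, apply Lemma \ref{lem:nb} ii) to each of the at most $l^2$ ports defining $Z_{y,l}$. It shows that in the limit $\P(Z_{y,l}\subset Z_{x,l'})\to1$ as $l'\to\infty$. By strong connectivity, $Z=\bigcup_lZ_{x,l}$ does not depend on $x$. It is thus an invariant random subset of $\partial\Gamma$. It cannot have one or two points with positive probability, since averaging the uniform measure on it would give an invariant measure.

It follows that there are $l,L$ and $c'>0$ such that, for large $k$, the expected number of \emph{branching} sites is at least $c'N$. A closed site $x$ is branching if its $10R_k$-ball is good, and there are ports $i,j_1,j_2,j_3$ within distance $R_k$ such that
\[
|\psi_x^*(i)|\geq1/l,\qquad|\psi_x(j_b)|\geq1/l\quad(b=1,2,3),
\]
and $x$ is an $L$-centre of $j_1,j_2,j_3$.

Whether $x$ is branching, and the choice of these ports, do not involve $z_x$. Apply Lemma \ref{lem:nb} i) with $\eps=1/6$ to
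\[
S^\Lambda_{j_bi}=S^{\Lambda\cup\{x\}}_{j_bi}+\zeta_x\psi_x(j_b)\psi_x^*(i).
\]
With probability at least $1/2$, all three of these entries have modulus at least $1/(24l^2)$. But the columns of $S^\Lambda$ are unit vectors, so there are at most $K_l|\Lambda|$ quadruples $(i,j_1,j_2,j_3)$ with this property. Each of them serves a bounded number of sites $x$. Hence $c'N\leq K_{l,L}\,e^{-t_k}N$, which is false for large $k$. \qed

\section{Upper Bound on the Retention}\label{sec:retention}

\begin{prop}\label{prop:ret}
For every $c\in(0,1)$ there are $T,\delta>0$, depending only on $c,d,m,M,\kappa$, with the following property. If $t\geq1/\delta$ and $\int_t^{t+T}I_n\leq\delta$ for all $n$, then $\Ret(t+T)\leq c$.
\end{prop}

We shall transport a family of cells backwards in time, until it yields an almost invariant function on all sites. This contradicts (\ref{gap}). The cells depend on all the phases, so we first need a law of large numbers which is uniform in the test function.

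\subsection{A uniform law of large numbers}

For real $f$ on $\Lambda_s$, put
\[
\cE_s(f)=\frac12\sum_{i,j}P_{ij}(f_i-f_j)^2=\sum_if_i^2-\sum_{i,j}P_{ij}f_if_j .
\]
For an open port $p$, let $\nu_p(f)=\sum_i\nu_p(i)f_i$, and similarly for $\nu_p^*$. Put
\[
X_p(f,f')=\sum_{i,j\neq p}f_if'_j\,\overline{S^{\Lambda_s}_{ij}}\,u_iv_j ,
\]
so that $|X_p(f,f')|\leq\|f\|_\infty\|f'\|_\infty$. We consider three functions of a closing:
\[
G_1=w_p\nu_p(f),\qquad G_2=w_p\nu_p(f)^2,
\]
\[
G_3=(w_p-|\xi_p|^2)\,\nu_p(f)\nu_p^*(f)-2\Re\big(\xi_pX_p(f,f)\big).
\]
By (\ref{close}), if $f_p=\nu_p(f)$, then $G_3$ is the increment of $\cE(f)$ when $p$ closes. Its average over $z_p$ vanishes.

\begin{lem}\label{lem:lln}
Assume $\int_t^{t+T}I_n\leq\delta\leq2^{-6}$. For $G\in\{G_1,G_2,G_3\}$ and an interval $J\subset[t,t+T]$, let
\[
\cM(f)=\sum_{p:\,t_p\in J}G-\int_J\sum_{p\in\Lambda_s}\E_{z_p}G\ ds,
\]
where each term of the first sum is evaluated just before $p$ closes. Then
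\[
\E\sup_{f:\Lambda_t\to[-1,1]}|\cM(f)|\leq K_T\,\delta^{1/12}e^{-t}N .
\]
\end{lem}

\begin{proof}
Let $\alpha=\delta^{1/6}$. For arbitrary real vectors $h,h'$, define $\cM(h,h')$ like $\cM(f)$, with $\nu_p(f)$, $\nu_p^*(f)$, $X_p(f,f)$ replaced by the projections on the unit disc of $\nu_p(h)$, $\nu_p^*(h)$, $X_p(h,h')$. This is a compensated sum of bounded jumps, which occur at rate at most $|\Lambda_t|$. Hence, conditionally on the state at time $t$,
\begin{equation}\label{expmart}
\E e^{\lambda\cM(h,h')}\leq e^{K\lambda^2T|\Lambda_t|},\qquad|\lambda|\leq1 .
\end{equation}

Given $f$, let $\pi_f$ be the law under which all the $h_i,h_i'$ are independent, equal to $\mathrm{sign}(f_i)/\alpha$ with probability $\alpha|f_i|$, and zero otherwise. They have mean $f_i$ and variance at most $1/\alpha$. Put $\mu_p=\|\nu_p\|_\infty+\|\nu_p^*\|_\infty$. Under $\pi_f$, the variances of $\nu_p(h)$ and $\nu_p^*(h)$ are at most $\mu_p/\alpha$. The variance of $X_p(h,h')$ is at most
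\begin{align*}
&\frac1\alpha\sum_i|u_i|^2\Big|\sum_j\overline{S^{\Lambda_s}_{ij}}v_jf_j\Big|^2
+\frac1\alpha\sum_j|v_j|^2\Big|\sum_i\overline{S^{\Lambda_s}_{ij}}u_if_i\Big|^2\\
&\qquad+\frac1{\alpha^2}\sum_{i,j}P_{ij}|u_i|^2|v_j|^2\ \leq\ \frac{2\mu_p}{\alpha^2}.
\end{align*}
Each $G$ is Lipschitz in these three quantities, with constant $K(w_p+|\xi_p|)$. The mean of this constant over $z_p$ is at most $K\sqrt{w_p}$. Moreover $w_p\mu_p\leq2(\sum_{i\neq p}(P_{ip}^2+P_{pi}^2))^{1/2}$. By H\"older's inequality,
\[
\E\sup_f\Big|\cM(f)-\int\cM\,d\pi_f\Big|\leq\frac K\alpha\,\E\int_J\sum_p\sqrt{w_p\mu_p}\ ds\leq\frac K\alpha\,\delta^{1/4}e^{-t}N .
\]

Let $\pi$ be the law under which the coordinates are independent, equal to $\pm1/\alpha$ with probability $\alpha/2$ each, and zero otherwise. The relative entropy of $\pi_f$ with respect to $\pi$ is at most $6\alpha|\Lambda_t|$. The entropy inequality gives, simultaneously for all $f$,
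\[
\lambda\int\cM\,d\pi_f\leq6\alpha|\Lambda_t|+\ln\int e^{\lambda\cM}d\pi .
\]
Take $\lambda=\pm\sqrt\alpha$, and use Jensen's inequality and (\ref{expmart}). We obtain $\E\sup_f|\int\cM\,d\pi_f|\leq K_T\sqrt\alpha\,e^{-t}N$.
\end{proof}

The functions $G_2$ and $G_3$ are quadratic in $f$. So the lemma also applies to their sums over a family $(f_a)$ with $\sum_a|f_a|\leq1$: use $f=\sum_a\pm f_a$ and average over the signs.

\subsection{Proof of Proposition \ref{prop:ret}}

Let $\tau_0=20/c^2$. Fix $T\geq\tau_0+1$, to be specified at the end. Suppose that no $\delta$ works. We then have a sequence of examples with $\delta\to0$, $t\to\infty$ and $\Ret(t')>c$, where $t'=t+T$. Below, $o(1)$ refers to this sequence.

In each example, choose first a radius $r$ witnessing $\Ret(t')>c$. Then choose $R$ with $r/R=o(1)$ and $Me^{t'}/R=o(1)$. Finally choose $n$ so large that (c) holds, that cells of radius $r$ retain at least $c\,\nn$ in expectation, where $\nn=e^{-t'}N$, and that only $o(N)$ sites lie in some $R$-ball which is not good. Let $(A_a)$ be a maximising family of cells, chosen as a function of $S^{\Lambda_{t'}}$, and let $o_a$ be the centres of balls of radius $r$ containing them.

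Define $f=(f_a)$ on $\Lambda_{t'}$ by $f_a=1_{A_a}$. Extend it to $\Lambda_t$ backwards in time, by setting $f(p)=\nu_p(f)$ for a port $p$ which closes in $(t,t']$. Here $\nu_p$ is taken just before the closing. We have $f_a\geq0$ and $\sum_af_a\leq1$. We write $\|f(i)\|$ for the Euclidean norm in $a$.

\medskip\noindent
{\bf Step 1: the weights hardly change.} While $i$ is open, its diagonal entry is a martingale. By (\ref{close}), the expected total quadratic variation of these martingales on $[t,t']$ is
\[
\E\int_t^{t'}\sum_{i\neq p}\frac{P_{ip}P_{pi}}{w_p}\,ds\leq\E\int_t^{t'}\sum_p\max_{i\neq p}P_{ip}\ ds\leq\delta^{1/2}e^{-t}N .
\]
Hence, for any random $h$ with values in $[0,1]$, uniformly in $s\in[t,t']$,
\begin{equation}\label{weights}
\E\sum_{i\in\Lambda_s}w_i(s)h_i=\E\sum_{i\in\Lambda_{t'}}w_i(t')h_i+\E\sum_{s<t_p\leq t'}w_ph_p+o(\nn),
\end{equation}
where $w_p$ in the last sum is the weight at the closing.

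\medskip\noindent
{\bf Step 2: the norm grows and the energy does not.} At time $s=t'-\tau$, put
\[
\cN(\tau)=\frac1\nn\E\sum_iw_i\|f(i)\|^2,\qquad\cA(\tau)=\frac1\nn\E\sum_pw_p\|\nu_p(f)\|^2,
\]
and $\cE(\tau)=\nn^{-1}\E\sum_a\cE_s(f_a)$, the sums being over $\Lambda_s$. Lemma \ref{lem:lln} and (\ref{weights}) give, uniformly in $\tau\leq T$,
\[
\cE(\tau)=\cE(0)+o(1),\qquad\cN(\tau)=\bar\cN(\tau)+o(1),\qquad\bar\cN(\tau):=\cN(0)+\int_0^\tau\cA .
\]
Moreover,
\[
\cN-\cE=\frac1\nn\E\sum_pw_p\langle f(p),\nu_p(f)\rangle\leq\sqrt{\cN\cA}.
\]
At $\tau=0$ the left hand side is the mass retained by the cells. So $\cN(0)-\cE(0)\geq c$, and $\cE(0)\leq1$. It follows that
\[
\bar\cN'=\cA\geq\frac{(\bar\cN-\cE(0))^2}{\bar\cN}-o(1).
\]
The right hand side is at least $c^2/5$ while $\bar\cN\leq4$, and it is always at least $\bar\cN-3$. Thus $\bar\cN(\tau_0)\geq4$, and $\cA(\tau)\geq e^{\tau-\tau_0}$ for $\tau\geq\tau_0$.

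Now consider the ports which close in $(t,t+1]$. Their expected number is $\nn'=(1-e^{-1})e^T\nn$. Let $\Var_{\nu_p}f=\nu_p(\|f\|^2)-\|\nu_p(f)\|^2$. At each time $s$ we have $\sum_pw_p\Var_{\nu_p}f\leq2\sum_a\cE_s(f_a)$. Applying Lemma \ref{lem:lln} again,
\begin{align}
\E\sum_{t<t_p\leq t+1}w_p\|f(p)\|^2&\geq(e^{-\tau_0}-o(1))\,\nn',\label{norm}\\
\E\sum_{t<t_p\leq t+1}w_p\Var_{\nu_p}f&\leq(4e^{-T}+o(1))\,\nn'.\label{var}
\end{align}

\medskip\noindent
{\bf Step 3: the cells stay near their centres.} Let
\[
D(i)=\sum_af_a(i)\min(1,\dist(i,o_a)/R).
\]
Then $D\leq r/R$ on $\Lambda_{t'}$. At a closing, $D(p)\leq\nu_p(D)+\nu_p(\dist(p,\cdot))/R$. Put $b(s)=\E\sum_{s<t_p\leq t'}w_pD(p)$. We use Lemma \ref{lem:lln} for $G_1$, the identity $\sum_pw_p\nu_p(D)=\sum_iw_iD(i)$, and then (\ref{weights}) and (\ref{tight}). This gives $b(s)\leq\int_s^{t'}b+o(\nn)$. By Gronwall's lemma,
\begin{equation}\label{far}
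b(t)=o(\nn).
\end{equation}

\medskip\noindent
{\bf Step 4: from ports to all sites.} Fix $s\in[t,t+1]$. For $x\notin\Lambda_s$, let $w(x)=\|\psi_x\|^2$ and $\nu_x=|\psi_x|^2/w(x)$ be computed in $S^{\Lambda_s\cup\{x\}}$. Put
\[
F(x)=\nu_x(f),\qquad\cV(x)=w(x)\Var_{\nu_x}f,
\]
and let $\hat D(x)$ be defined like $D$, with $F$ in place of $f$. For $x\in\Lambda_s$, set all these quantities to zero.

They involve the closing times only through $(\max(t_y,s))_y$. Their law given $t_x\leq s$ is therefore the same as their law given $t_x=s$. In the latter case they are the quantities attached to the closing of $x$.

Let $\langle\cdot\rangle$ denote the expectation together with two further averages. One is over $s\in[t,t+1]$, with density proportional to $e^{-s}$. The other is over a pair $(x,y)$ chosen with probability $|S_{yx}|^2/N$. Both $x$ and $y$ are uniform. Since $t\to\infty$, the estimates (\ref{norm})--(\ref{far}) become
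\begin{equation}\label{sites}
\langle w\|F\|^2\rangle\geq e^{-\tau_0}-o(1),\qquad\langle\cV\rangle\leq4e^{-T}+o(1),\qquad\langle w\hat D\rangle=o(1).
\end{equation}

\medskip\noindent
{\bf Step 5: contradiction with nonamenability.} Let $0<\beta\leq1/2$ and $\Psi(x)=w(x)^\beta F(x)$. Truncate the component $\Psi_a$ to the $R$-ball around $o_a$, and discard it if this ball is not good. Since $w^{2\beta}\hat D\leq(w\hat D)^{2\beta}$, this changes $\Psi$ by $o(1)$ in mean square. Applying (\ref{gap}) to each truncated component, we get
\begin{equation}\label{lower}
\langle\|\Psi(x)-\Psi(y)\|^2\rangle\geq\kappa e^{-\tau_0}-o(1).
\end{equation}

We now bound the left hand side from above. Terms with $x=y$ vanish. Let $0<\eps<1$ and $c'=c_\eps^2/2$. By Lemma \ref{lem:nb} iii) and (\ref{entropy}), outside an event of probability $K\eps+o(1)$, both sites are closed and
\[
\sum_j\min(|\psi_x(j)|^2,|\psi_y(j)|^2)\geq c'w(y).
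\]
Here $K$ depends only on $d,m,M$. For every $j$ we have $\|F(x)-F(y)\|^2\leq2\|F(x)-f(j)\|^2+2\|F(y)-f(j)\|^2$. So outside the exceptional event,
\[
w(x)\geq c'w(y),\qquad c'w(y)\|F(x)-F(y)\|^2\leq2\cV(x)+2\cV(y).
\]
As $w(x)$ and $w(y)$ have the same law, the first inequality gives
\[
\langle|w(x)^\beta-w(y)^\beta|\rangle=2\langle(w(y)^\beta-w(x)^\beta)_+\rangle\leq2(1-c'^\beta)+K\eps+o(1).
\]
Moreover,
\[
\|\Psi(x)-\Psi(y)\|^2\leq2|w(x)^\beta-w(y)^\beta|+4\big(w(y)\|F(x)-F(y)\|^2\big)^{2\beta}.
\]
Combining these bounds with (\ref{sites}), (\ref{lower}) and Jensen's inequality yields
\[
\kappa e^{-\tau_0}\leq K\eps+4(1-c'^\beta)+4(16e^{-T}/c')^{2\beta}.
\]
This is false if we choose $\eps$ small, then $\beta$ small, and then $T$ large. These choices depend only on $c,d,m,M,\kappa$. \qed

\section{Continuity of the Transition}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
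Let $\eps>0$. Choose $c$ such that $K(\ln(1/c))^{-1/5}\leq\eps$, with the constant of Proposition \ref{prop:criterion}. Take $T,\delta$ from Proposition \ref{prop:ret}, and then $t_*$ from Proposition \ref{prop:flat}. None of these numbers depends on the point of our neighbourhood.

At any such point, after passing to a subsequence of $(X_n)$, we have $\Ret(t+T)\leq c$ for some $t\leq t_*$. Proposition \ref{prop:criterion} and (\ref{compare}) then give
\[
\theta_R\geq\theta\geq\liminf_n\Theta_n(t+T)-\eps\geq\theta_R-\frac{Me^{2(t_*+T)}}R-\eps .
\]
So $|\theta_R-\theta|\leq2\eps$ on the whole neighbourhood when $R$ is large.
\end{proof}

This proves that (\ref{theta}) is continuous in the three settings. The Appendix completes the proofs of Theorems \ref{thm:walks} and \ref{thm:anderson}.

\section{Appendix}

The arguments below are of a standard type, see \cite{GVWW,JL,SW}.

\medskip\noindent
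{\bf Zero--one law.} Let $S_{yx}\neq0$ with $x\neq y$, and let $B\ni x,y$ be finite. Lemma \ref{lem:nb} iii), with $\Lambda=B^c$, gives
\[
\P\big(1-|\rr_x^B|^2<\tfrac12c_\eps^2(1-|\rr_y^B|^2)\big)\leq2\eps' .
\]
Letting $B$ increase and then $\eps\to0$, we get $\P(|\rr_x|=1>|\rr_y|)=0$. By strong connectivity, the event $\{|\rr_x|<1\}$ does not depend on $x$. It is therefore invariant, and by ergodicity it has probability one if $\theta>0$ and zero otherwise.

\medskip\noindent
{\bf End of the proof of Theorem \ref{thm:walks}.} The amplitude $b_k(x)$ is $z_x$ times a homogeneous polynomial of degree $k-1$ in the other phases. Expanding (\ref{SL}) shows that $z_x\rr_x=\sum_kb_k(x)$, an orthogonal sum in $L^2(\P)$. So (\ref{theta}) is the escape probability.

Let $b(\lambda)=\sum_kb_k(x)\lambda^k$ for $|\lambda|<1$. Then $\langle x,(1-\lambda\mathsf U)^{-1}x\rangle=1/(1-b(\lambda))$. The absolutely continuous part of the spectral measure $\mu_x$ therefore has as density the boundary value of $(1-|b|^2)/|1-b|^2$. By rotation invariance of the phases, the boundary value of $b$ has the law of $z_x\rr_x$. Averaging first over $z_x$, we find that the expected absolutely continuous mass of $\mu_x$ is
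\[
\E\,\frac{1-|\rr_x|^2}{|1-z_x\rr_x|^2}=\P(|\rr_x|<1),
\]
which is one if $\theta>0$ and zero otherwise. \qed

\medskip\noindent
{\bf End of the proof of Theorem \ref{thm:anderson}.} Let $\gamma'=\gamma+\eps$, and put
\[
\rr_\eps=\frac{E+\Sigma(E+i\eps)-i\gamma'}{E+\Sigma(E+i\eps)+i\gamma'}.
\]
Up to $O(\eps/\gamma)$, the random variable in (\ref{thetaH}) equals $1-|\rr_\eps|^2$. Note that $\Sigma(E+i\eps)$ is the self-energy at energy $E$ for the potential $V-i\eps$.

Averaging a bounded holomorphic function of $v$, $\Im v<0$, over a real Cauchy shift of width $\gamma$ gives its value at $v-i\gamma$. Hence $\E(\rr_\eps|V_B)$ is obtained by taking the potential $V-i\eps$ on $B$ and $-i\gamma'$ outside. By (\ref{SH}), it is the value of $\rr_e^B$, for the parameter $\gamma'$, at the potential $V_B-i\eps$. This has two consequences.

First, $\E(\rr_\eps|V_B)\to\rr_e^B$ almost surely as $\eps\to0$. So $\rr_\eps\to\rr_e$ weakly in $L^2$.

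Second, $\E(\rr_\eps|V_B)$ is a conditional expectation of the variable $\rr_e^B$ of the model with disorder $\gamma'$, whose potential is $V$ plus an independent Cauchy potential of width $\eps$. Letting $B$ increase, we get $\E|\rr_\eps|^2\leq1-\theta(\Gamma,E,\gamma+\eps)$, with $\theta$ given by (\ref{theta}). By the continuity already proved, the right hand side tends to $\E|\rr_e|^2$.

Thus $\rr_\eps\to\rr_e$ in $L^2$. The limit (\ref{thetaH}) therefore exists and equals (\ref{theta}).

Let $O=\{E:\theta>0\}$. By the zero--one law and Fubini's theorem, almost surely, $\Im\Sigma(E+i0)>0$ for almost every $E\in O$, and $\Im\Sigma(E+i0)=0$ for almost every $E\notin O$. So the absolutely continuous density of the spectral measure of $e$ is positive almost everywhere on $O$, and vanishes almost everywhere outside.

The singular part of this measure is carried by the energies at which the Green function diverges. At these energies $\Im\Sigma(E+i\eps)\to0$. Inside $O$, the set where $\Im\Sigma(E+i\eps)\to0$ has Lebesgue measure zero and does not depend on $V_e$. The integral of the spectral measure over $V_e$ is Lebesgue measure \cite{SW}, so this set almost surely carries no mass. The same holds at every vertex. \qed

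\end{document}
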